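\documentclass[11pt]{article}

\title{The ECH index and invariant sets in low-dimensional dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\eqdef}{\;{:=}\;}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\op}{\operatorname}

\begin{document}

\setcounter{tocdepth}{2}

\maketitle

\begin{abstract}
Le Calvez and Yoccoz showed that a finitely punctured sphere has no
minimal homeomorphism. Cristofaro-Gardiner and Prasad proved a version
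of this for Reeb flows on closed 3-manifolds with torsion first Chern
class, and for monotone area-preserving diffeomorphisms of closed
surfaces. Their argument uses holomorphic curves detected by the
embedded contact homology (ECH) index, and their hypotheses serve to
bound the topology of these curves.

We prove three results. First, holomorphic curves of small transverse
area in a four-dimensional symplectization converge to invariant sets,
with no bound on their topology. Second, every Reeb flow on a closed
connected 3-manifold has the Le Calvez-Yoccoz property: no nonempty
open invariant set is minimal. In fact every proper compact
neighborhood of the closure of the periodic orbits contains an
invariant continuum which reaches its boundary. Third, the
corresponding statements hold for area-preserving homeomorphisms of
closed surfaces in every rational Hamiltonian isotopy class, with no
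smoothness or monotonicity assumption. In particular they hold for
Hamiltonian homeomorphisms in every genus.
\end{abstract}

\tableofcontents

\section{Introduction}
\label{sec:intro}

This section recalls the problem, states the results, and explains
where the ECH index comes in. The definitions concerning holomorphic
curves are postponed to \S\ref{sec:curves}.

\subsection{The Le Calvez-Yoccoz property}

Consider a flow or a homeomorphism on a closed connected manifold $X$.
Orbits and invariance always refer to both directions of time. An open
invariant set is {\bf minimal\/} if every orbit in it is dense in it.
The system has the {\bf Le Calvez-Yoccoz property\/} if no nonempty
open invariant set is minimal. A compact invariant set $\Lambda$ is
{\bf locally maximal\/} if it has a neighborhood all of whose invariant
subsets are contained in $\Lambda$. Throughout the paper,
\[
P\subset X
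\]
denotes the closure of the union of the periodic orbits.

Answering a question of Ulam, Le Calvez and Yoccoz \cite{ly} proved
that a homeomorphism of $S^2$ cannot be minimal on the complement of a
finite invariant set. Franks \cite{franks} and Salazar \cite{salazar}
refined this using the Conley index. These arguments compare fixed
point indices with Lefschetz numbers, and they depend on the topology
of the sphere.

Holomorphic curves give a different approach. They were used to find
invariant sets by Ginzburg-G\"urel \cite{gg} for pseudo-rotations, and
by Fish-Hofer \cite{fh} and Prasad \cite{prasad} for energy levels in
$\R^4$. The work closest to ours is that of Cristofaro-Gardiner and
Prasad \cite{cp}. They established the Le Calvez-Yoccoz property, and
the stronger assertion in Corollary~\ref{cor:LY}(a) below, for:
\begin{itemize}
\item Reeb flows on closed 3-manifolds for which the contact structure
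  has torsion first Chern class;
\item smooth area-preserving maps of closed surfaces which are
  monotone, meaning that on the mapping torus, the first Chern class
  of the vertical tangent bundle is a multiple of the class of the
  area form, and the latter class is rational up to scale.
\end{itemize}
To our knowledge, the question has remained open for general contact
structures, for general rational classes of surface diffeomorphisms,
and for homeomorphisms in positive genus, even Hamiltonian ones.

\subsection{Results}

We answer the question in all three cases.

\subsubsection{Reeb flows}

The following is proved in \S\ref{sec:reeb}. The contact form may be
degenerate, and the contact structure is arbitrary.

\begin{theorem}
\label{thm:reeb}
Let $Y$ be a closed connected 3-manifold, and consider the Reeb flow of
a contact form on $Y$. Let $N\neq Y$ be a compact set whose interior
contains $P$. Then there is a compact connected invariant set
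$K\subset N$ which intersects both $P$ and $\partial N$.
\end{theorem}

\subsubsection{Surface homeomorphisms}

Let $\Sigma$ be a closed connected surface of genus $g$ with an area
form $\omega$. A diffeomorphism $\phi$ preserving $\omega$ has a
mapping torus $Y_\phi$, obtained from $[0,1]\times\Sigma$ by gluing
$(1,x)$ to $(0,\phi(x))$, and $\omega$ induces a closed $2$-form
$\omega_\phi$ on $Y_\phi$. A Hamiltonian isotopy identifies the mapping
tori of its endpoints, respecting the classes $[\omega_\phi]$.

\begin{definition}
\label{def:rational}
A Hamiltonian isotopy class $\Phi$ of diffeomorphisms preserving
$\omega$ is {\bf rational\/} if for $\phi\in\Phi$, the class
$[\omega_\phi]\in H^2(Y_\phi;\R)$ is a real multiple of an integral
class. It has {\bf rational direction\/} if $g\ge 2$, its members are
isotopic to the identity, and their flux in $H^1(\Sigma;\R)$ is a real
multiple of an integral class.
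\end{definition}

\begin{theorem}
\label{thm:homeo}
Suppose that $\Phi$ is rational or has rational direction. Let $f$ be a
homeomorphism of $\Sigma$ which is a uniform limit of members of
$\Phi$. Let $N\neq\Sigma$ be a compact set whose interior contains $P$.
Then there is a compact set $K\subset N$ with $f(K)=K$, such that some
connected component of $K$ intersects both $P$ and $\partial N$.
\end{theorem}

This is proved in \S\ref{sec:homeo}.

\begin{example}
If $\Phi$ is the class of the identity, then $f$ is an arbitrary
Hamiltonian homeomorphism. Some hypothesis on $\Phi$ is needed, because
the torus has minimal translations.
\end{example}

\subsubsection{Consequences}

The next three statements are deduced in \S\ref{sec:cor}.

\begin{corollary}
\label{cor:LY}
For a flow as in Theorem~\ref{thm:reeb}, or a homeomorphism as in
Theorem~\ref{thm:homeo}:
\begin{description}
\item{(a)} The only locally maximal compact invariant set containing
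  all periodic orbits is the whole manifold.
\item{(b)} The Le Calvez-Yoccoz property holds.
\item{(c)} Every proper closed invariant set is contained in a strictly
  larger one, and the points whose orbits are not dense form a dense
  set.
\end{description}
\end{corollary}

\begin{corollary}
\label{cor:anosov}
If $P$ is a uniformly hyperbolic set for a Reeb flow on a closed
connected 3-manifold, then the flow is Anosov.
\end{corollary}

Contreras and Mazzucchelli \cite{cm} proved this under a Kupka-Smale
hypothesis, and for torsion first Chern class it follows from
\cite{cp}.

\begin{corollary}
\label{cor:SHS}
Let $(\lambda,\omega)$ be a stable Hamiltonian structure on a closed
connected 3-manifold, such that $[\omega]$ is a real multiple of an
integral class. Then the points whose Reeb trajectories are not dense
form a dense set.
\end{corollary}

\subsection{The role of the ECH index}
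\label{sec:role}

We work in the framework of Hutchings \cite{ir}, which treats contact
manifolds and mapping tori together. The main idea of that paper is
that the relative homology class of a holomorphic curve controls its
geometry, through two integers. The ECH index $I$ bounds the dimension
of the moduli space, and a companion index $J_0$ bounds the negative
Euler characteristic.

The index $I$ supplies the curves that we need. It grows faster than
area, so a long chain of curves with $I=2$ through a given point must
include one of small area. This mechanism is familiar from
\cite{chp,eh,cp}, and we review it in \S\ref{sec:curves}.

In \cite{cp}, the index $J_0$ is then used to bound the topology of
these curves, so that a compactness theorem applies. This step requires
$J_0$ to be comparable to $I$. However, the first Chern class enters the
two indices with opposite signs, which is the source of the torsion and
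monotonicity hypotheses; see Remark~\ref{rem:J0}.

We show that the information provided by $I$ is enough. The new
ingredient is Proposition~\ref{prop:limit}, which says that curves of
small area follow the flow, whatever their topology. In a flow box, such
a curve projects to a set of small measure in a transversal disc. One
can therefore make a given function subharmonic on the curve by adding
a correction which is small in $C^1$, and then apply the maximum
principle. This is adapted from the theorem of Hartogs-Rosenthal
\cite{hr} on rational approximation on sets of measure zero, and from
its quantitative form due to Alexander \cite{alexander}.

The plan of following a curve of small area from its ends to a
prescribed point comes from \cite{cp}. To carry it out for
homeomorphisms, we also need an estimate that does not involve the
derivatives of the approximating diffeomorphisms. This is given in
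\S\ref{sec:sheets}.

\section{Holomorphic curves of small area}
\label{sec:curves}

We now collect the facts about ECH and periodic Floer homology (PFH)
that will be used, and derive the existence of curves of small area.
Coefficients are in $\Z/2$.

\subsection{Setup}

A {\bf stable Hamiltonian structure\/} on an oriented 3-manifold $Y$
consists of a $1$-form $\lambda$ and a closed $2$-form $\omega$ such
that $\lambda\wedge\omega>0$ and $d\lambda$ is a function times
$\omega$. Write $\xi\eqdef\op{Ker}(\lambda)$. The {\bf Reeb vector
  field\/} $R$ spans the kernel of $\omega$ and has $\lambda(R)=1$. Its
closed orbits are the {\bf Reeb orbits\/}. Our two examples are
$(\lambda,d\lambda)$ for a contact form $\lambda$, and
$(dt,\omega_\phi)$ on a mapping torus, where $t$ is the $[0,1]$
coordinate.

Let $s$ be the first coordinate on $\R\times Y$; we call it the {\bf
  height\/}. An almost complex structure $J$ on $\R\times Y$ is {\bf
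  admissible\/} if it is invariant under translation in $s$, satisfies
$J\partial_s=R$, and restricts to an $\omega$-compatible complex
structure on $\xi$. If $u:C\to\R\times Y$ is $J$-holomorphic, then
$u^*\omega\ge0$. The {\bf area\/} of $u$ will always mean the transverse
area
\[
\int_C u^*\omega.
\]

When $Y$ is closed and all Reeb orbits are nondegenerate, a {\bf
  curve\/} means a nonconstant $J$-holomorphic map from a connected
punctured compact Riemann surface, asymptotic at each puncture to a
Reeb orbit with $s\to+\infty$ or $s\to-\infty$. The height is a proper
function on a curve. We use the same letter for a curve and its image.

\subsection{The two indices}

An {\bf orbit set\/} $\alpha$ is a finite collection of embedded Reeb
orbits $\alpha_i$ with positive integer multiplicities $m_i$. It is a
{\bf generator\/} if its hyperbolic orbits have multiplicity one. Let
$\alpha$ and $\beta$ be orbit sets in the homology class $\Gamma\in
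H_1(Y)$, and let $Z$ be a relative homology class of $2$-chains with
boundary $\alpha-\beta$. The indices of \cite{ir} are
\[
\begin{split}
I(\alpha,\beta,Z) &= c_\tau(Z)+Q_\tau(Z)+\mu_\tau(\alpha)-\mu_\tau(\beta),\\
J_0(\alpha,\beta,Z) &= -c_\tau(Z)+Q_\tau(Z)+\mu'_\tau(\alpha)-\mu'_\tau(\beta).
\end{split}
\]
Here $c_\tau$ and $Q_\tau$ are the first Chern class and the
self-intersection number, relative to a trivialization $\tau$ of $\xi$
over the orbits. The term $\mu_\tau(\alpha)$ is the sum of the
Conley-Zehnder indices of the first $m_i$ iterates of each $\alpha_i$,
and $\mu'_\tau(\alpha)$ omits the last iterate.

Both indices are additive under concatenation of relative classes. If
$\alpha=\beta$, so that $Z\in H_2(Y)$, then the ambiguity formulas in
\cite[\S2.8 and \S6.2]{ir} read
\begin{align}
\label{eqn:Iamb}
I(\alpha,\alpha,Z) &= \langle c_1(\xi)+2\op{PD}(\Gamma),Z\rangle,\\
\label{eqn:Jamb}
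J_0(\alpha,\alpha,Z) &= \langle -c_1(\xi)+2\op{PD}(\Gamma),Z\rangle.
\end{align}

\subsection{The $U$ map}

Fix a point $y\in Y$ which is on no Reeb orbit, and a generic admissible
$J$. For a mapping torus, assume that the {\bf degree\/}
$d\eqdef\Gamma\cdot[\Sigma]$ is larger than $g$. The index inequality
and the inequality for unions, \cite[\S4 and \S5]{ir}, imply that a
holomorphic current with $I=2$ between two generators consists of an
embedded part of Fredholm index two and of covers of $\R$-invariant
cylinders. Counting those currents which pass through $(0,y)$ defines a
chain map $U$ on the ECH or PFH complex; see \cite{ht,eh}.

\begin{definition}
A {\bf $U$-chain\/} of length $k$ consists of generators
$\alpha(0),\ldots,\alpha(k)$, together with holomorphic currents from
$\alpha(i-1)$ to $\alpha(i)$ for $i=1,\ldots,k$, each of which has
$I=2$ and passes through $(0,y)$.
\end{definition}

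If $x$ is an element of the chain complex with $U^kx\neq0$, then some
generator appearing in $x$ is the start of a $U$-chain of length $k$.

\subsection{Contact manifolds}

Let $Y$ be closed and connected, with a contact structure $\xi$. For a
nonzero class $\sigma$ in ECH and a nondegenerate contact form $\lambda$
for $\xi$, the spectral invariant $c_\sigma(\lambda)$ is the least $L$
such that $\sigma$ is represented by a sum of generators of action
$\int_\alpha\lambda\le L$. It extends to a $C^0$-continuous function of
all contact forms for $\xi$.

The next theorem combines Taubes's isomorphism \cite{taubes} with the
structure of Seiberg-Witten Floer homology and the Weyl law of
\cite{chr}. It is stated in this form in \cite[\S2.4 and \S2.5]{chhl}.

\begin{theorem}
\label{thm:weyl}
Let $\Gamma\in H_1(Y)$ be a class such that
$c_1(\xi)+2\op{PD}(\Gamma)$ is torsion. Then there are nonzero classes
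$\sigma_0,\sigma_1,\ldots$ in $ECH(Y,\xi,\Gamma)$ with
$U\sigma_{k+1}=\sigma_k$, such that for every contact form $\lambda$
for $\xi$,
\[
\lim_{k\to\infty}\frac{c_{\sigma_k}(\lambda)^2}{k}=2\int_Y\lambda\wedge d\lambda.
\]
\end{theorem}

A class $\Gamma$ as above always exists, because $c_1(\xi)$ is divisible
by two.

\begin{lemma}
\label{lem:contactCurves}
Let $\lambda$ be a contact form on $Y$ and let $\epsilon>0$. Then there
is a number $L$ with the following property. Let $\lambda'$ be a
nondegenerate contact form with the same kernel, sufficiently close to
$\lambda$. Let $y$ be on no Reeb orbit of $\lambda'$, and let $J$ be
generic. Then there is a curve through $(0,y)$ of area less than
$\epsilon$, whose ends are at Reeb orbits of period at most $L$.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:weyl} we can choose $k$ so that $L\eqdef
c_{\sigma_k}(\lambda)+1$ is less than $k\epsilon$. If $\lambda'$ is
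close to $\lambda$, then $c_{\sigma_k}(\lambda')\le L$. Since
$U^k\sigma_k\neq0$, there is a $U$-chain of length $k$ starting at a
generator of action at most $L$. By Stokes's theorem, the area of each
current in the chain is the drop in action across it. Hence all of the
generators have action at most $L$, and one of the currents has area at
most $L/k$. Take its component through $(0,y)$.
\end{proof}

\subsection{Mapping tori}

Write $A\eqdef\int_\Sigma\omega$. A class $\Gamma\in H_1(Y_\phi)$ of
degree $d>g$ is {\bf monotone\/}\footnote{This is a condition on
  $\Gamma$. It does not require $\phi$ to be monotone in the sense of
  \S\ref{sec:intro}.} if in real cohomology,
\begin{equation}
\label{eqn:monotone}
[\omega_\phi]=\frac{A}{2(d-g+1)}\big(c_1(\xi)+2\op{PD}(\Gamma)\big).
\end{equation}
The following is a consequence of the existence of $U$-cyclic elements,
proved in \cite{cppz} using the Lee-Taubes isomorphism \cite{lt}; see
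also \cite{cpz,eh}.

\begin{theorem}
\label{thm:cyclic}
Let $\Phi$ be a rational Hamiltonian isotopy class. Then there are
monotone classes $\Gamma$ of arbitrarily large degree such that for
every nondegenerate $\phi\in\Phi$, no power of $U$ vanishes on the
twisted PFH of $\phi$ in the class $\Gamma$.
\end{theorem}

\begin{lemma}
\label{lem:rationalCurves}
Let $\Phi$ be rational and let $\epsilon>0$. Then there is an integer
$d$ with the following property. Let $\phi\in\Phi$ be nondegenerate, let
$y\in Y_\phi$ be on no Reeb orbit, and let $J$ be generic. Then there is
a curve through $(0,y)$ of area less than $\epsilon$, whose ends are at
Reeb orbits of period at most $d$.
\end{lemma}

\begin{proof}
Take $\Gamma$ as in Theorem~\ref{thm:cyclic}, of degree $d$ so large
that $A/(d-g+1)<\epsilon$. There are $U$-chains of every length in the
class $\Gamma$, and there are only finitely many generators of degree
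$d$. So there is a $U$-chain of some length $k\ge1$ with
$\alpha(0)=\alpha(k)$. Its currents add up to a class $Z\in
H_2(Y_\phi)$. By the additivity of $I$ and equation \eqref{eqn:Iamb},
\[
2k=\langle c_1(\xi)+2\op{PD}(\Gamma),Z\rangle.
\]
By \eqref{eqn:monotone}, the total area of the $k$ currents is
$kA/(d-g+1)$. One of them therefore has area less than $\epsilon$, and
we take its component through $(0,y)$.
\end{proof}

\begin{remark}
\label{rem:J0}
By \eqref{eqn:Jamb}, the sum of $J_0$ over the same $k$ currents is
$2k-2\langle c_1(\xi),Z\rangle$. The index $I$ and the area determine
the second term only when $c_1(\xi)$ is a multiple of $[\omega_\phi]$.
Likewise, in the contact case, the ends of a class $Z$ determine
$c_\tau(Z)$ only when $c_1(\xi)$ is torsion. In general we have no bound
on the genus of the curves in Lemmas~\ref{lem:contactCurves} and
\ref{lem:rationalCurves}.
\end{remark}

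A class with rational direction can be made rational by adding area at
a fixed point. A similar device is used in \cite{prasad2}.

\begin{lemma}
\label{lem:surfaceCurves}
Suppose $\Phi$ is rational or has rational direction, and let
$\epsilon>0$. Then there is an integer $d$ such that each member of
$\Phi$ is a uniform limit of nondegenerate diffeomorphisms $\phi$ with
the following property: $\phi$ preserves an area form
$\omega'\ge\omega$, and the conclusion of Lemma~\ref{lem:rationalCurves}
holds for $(\Sigma,\omega',\phi)$.
\end{lemma}

\begin{proof}
If $\Phi$ is rational, take $\omega'=\omega$, and use the density of
nondegenerate maps in $\Phi$.

Otherwise $g\ge2$, and for $\phi\in\Phi$ an isotopy to the identity
identifies $Y_\phi$ with $S^1\times\Sigma$. We then have
\[
\op{PD}[\omega_\phi]=A[S^1]+cv,
\]
where $c>0$, the class $v\in H_1(\Sigma)$ is integral, and $cv$ is dual
to the flux. Fix $A'>A$ with $A'/c$ rational.

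Since $\chi(\Sigma)\neq0$, Lefschetz-Nielsen theory gives a fixed point
$x$ of $\phi$ whose trajectory under the isotopy is contractible. After
composing with a Hamiltonian diffeomorphism supported in an arbitrarily
small disc, we can assume that $\phi$ is the identity near $x$. Let
$\omega'$ be obtained from $\omega$ by adding a nonnegative $2$-form of
integral $A'-A$ supported in this neighborhood of $x$. Then $\phi$
preserves $\omega'$, and
\[
\op{PD}[\omega'_\phi]=A'[S^1]+cv.
\]
By Moser's theorem, a diffeomorphism isotopic to the identity takes
$\omega'$ to $(A'/A)\omega$. It conjugates $\phi$ to a map which is
isotopic to the identity and has flux dual to $cv$. Such maps form a
single Hamiltonian isotopy class for $(A'/A)\omega$. This class is
rational and does not depend on $\phi$. Apply
Lemma~\ref{lem:rationalCurves} to it, after a small Hamiltonian
perturbation to achieve nondegeneracy.
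\end{proof}

Lemmas~\ref{lem:contactCurves} and \ref{lem:surfaceCurves} provide
periodic orbits of bounded period for approximating systems. Passing to
a limit shows that $P$ is nonempty in both of the main theorems.

\section{Limits of curves of small area}
\label{sec:limit}

\subsection{Statement of the result}

Let $M$ be a 3-manifold without boundary, not necessarily compact. Let
$(\lambda_n,\omega_n)$ be stable Hamiltonian structures on $M$, with
admissible almost complex structures $J_n$. Assume that these converge
in $C^\infty_{\op{loc}}$ to a stable Hamiltonian structure
$(\lambda,\omega)$ and an admissible $J$. A {\bf leaf\/} in $\R\times M$
is the product of $\R$ with a Reeb trajectory of $(\lambda,\omega)$.

Let $u_n$ be proper $J_n$-holomorphic maps to $\R\times M$ from Riemann
surfaces without boundary, nonconstant on each component. Let $C_n$
denote the image of $u_n$. We make no assumption on the topology of the
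domains or on the integrals of $ds\wedge\lambda_n$. We write $|H|$ for
the Lebesgue measure of a set $H\subset\R$.

\begin{proposition}
\label{prop:limit}
Suppose that $\int u_n^*\omega_n\to0$, and that points $p_n\in C_n$
converge to $p\in\R\times M$. Then for every point $q$ in the leaf
through $p$, and every open neighborhood $V$ of $q$,
\begin{equation}
\label{eqn:heights}
\liminf_{n\to\infty}\,|s(C_n\cap V)|>0.
\end{equation}
In particular, $C_n$ intersects $V$ when $n$ is large.
\end{proposition}

For Reeb flows we will need only the last sentence. The bound
\eqref{eqn:heights} is for homeomorphisms.

\subsection{Local coordinates}
\label{sec:coordinates}

Write $p=(s_0,y)$, and translate so that $s_0=0$. Choose a closed
embedded disc $D\subset M$ transverse to $R$, with coordinates
$w=(w_1,w_2)$ identifying it with a round disc centered at $y$. If $r>0$
and $D$ are small, then the Reeb flow of $(\lambda_n,\omega_n)$ embeds
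$[-3r,3r]\times D$ in $M$ for large $n$, and these embeddings converge
smoothly. The same $r$ works for all $y$ in a compact subset of $M$. For
each $n$ we use the corresponding coordinates $(t,w)$, and we set
$z\eqdef s+it$.

In these coordinates $J_n\partial_s=\partial_t$, and $\omega_n$ is the
pullback of an area form on $D$ by the projection $\pi(z,w)\eqdef w$.
Since $J_n$ preserves $\op{Ker}(d\pi)$, there are $\omega_n$-compatible
complex structures $j_n(t,w)$ on $T_wD$ such that
\begin{equation}
\label{eqn:projection}
d\pi\circ J_n=j_n\circ d\pi.
\end{equation}
Let $m_n\eqdef\omega_n(\cdot,j_n\cdot)$, a family of metrics on $D$
depending on $t$. Define two nonnegative quadratic forms by
\[
S_n(v)\eqdef ds(v)^2+ds(J_nv)^2,\quad\quad
T_n(v)\eqdef m_n(d\pi(v),d\pi(v)).
\]
Their limits are denoted by $S$ and $T$. The form $T$ vanishes exactly
on the vectors tangent to the leaves, and $S+T$ is positive definite.

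Given a smooth function $F$, define another quadratic form by
\begin{equation}
\label{eqn:levi}
\begin{split}
L_nF(v)\eqdef{}& \op{Hess}F(v,v)+\op{Hess}F(J_nv,J_nv)\\
&+dF\big((\partial_{J_nv}J_n)v-(\partial_vJ_n)J_nv\big),
\end{split}
\end{equation}
where derivatives are taken in the coordinates $(s,t,w)$. Define $LF$ in
the same way using $J$. If $u$ is $J_n$-holomorphic and
$\zeta=\zeta_1+i\zeta_2$ is a holomorphic coordinate on its domain, then
differentiating the Cauchy-Riemann equation gives
\begin{equation}
\label{eqn:laplace}
\Delta(F\circ u)=L_nF(\partial_{\zeta_1}u).
\end{equation}
The leaves are $J$-holomorphic with coordinate $z$. So for $v$ tangent
to a leaf,
\begin{equation}
\label{eqn:leaf}
LF(v)=(\partial_s^2F+\partial_t^2F)\,|v|^2,
\end{equation}
where $|v|$ is the Euclidean norm.

\subsection{Two small corrections}

Let $Q$ be a closed disc in $\{|z|\le3r\}$, and consider the compact box
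$B\eqdef Q\times D$. The next lemma is the one place where the area
hypothesis is used. It is also where we need $D$ to have dimension two.

\begin{lemma}
\label{lem:transverse}
There are smooth functions $a_n(t,w)$ converging uniformly to zero, and
numbers $\delta_n\to0$, such that at every point of $C_n\cap B$ and for
every vector $v$,
\[
L_na_n(v)\ge T_n(v)-\delta_n|v|^2.
\]
\end{lemma}

\begin{proof}
The set $E_n\eqdef\pi(C_n\cap B)$ is compact because $u_n$ is proper. By
\eqref{eqn:projection}, the map $\pi\circ u_n$ has nonnegative Jacobian.
The area formula then gives
\[
\int_{E_n}\omega_n\le\int u_n^*\omega_n.
\]
Thus the measure of $E_n$ tends to zero. Choose smooth functions
$\rho_n:D\to[0,1]$, equal to $1$ on $E_n$, with $\|\rho_n\|_{L^4}\to0$.

For $t\in[-3r,3r]$, consider the elliptic operator
\[
A_{n,t}\eqdef\sum_{k,l=1}^2m_n^{kl}(t,w)\,\partial_{w_k}\partial_{w_l}
\;:\;W^{2,4}(D)\cap W^{1,4}_0(D)\longrightarrow L^4(D),
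\]
where $(m_n^{kl})$ is the inverse of the matrix of $m_n$. This is an
isomorphism \cite[Thm.\ 9.15]{gt}. It depends smoothly on $t$, and as
$n\to\infty$ it converges in operator norm, together with its
$t$-derivatives, to another family of isomorphisms. Hence
$A_{n,t}^{-1}$ and its first two $t$-derivatives are bounded
independently of $n$ and $t$. Define
\[
a_n(t,\cdot)\eqdef A_{n,t}^{-1}\rho_n.
\]
This function is smooth by elliptic regularity. Since $W^{2,4}(D)$
embeds in $C^1(D)$, we have
\begin{equation}
\label{eqn:small}
\sup_t\,\sum_{k=0}^2\big\|\partial_t^ka_n(t,\cdot)\big\|_{C^1(D)}\longrightarrow0.
\end{equation}

Now substitute $F=a_n$ in \eqref{eqn:levi}. Every term is controlled by
\eqref{eqn:small}, except for those with two derivatives in $w$. Writing
$e\eqdef d\pi(v)$ and using \eqref{eqn:projection}, the latter terms add
up to
\[
\op{Hess}_wa_n(e,e)+\op{Hess}_wa_n(j_ne,j_ne).
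\]
The vectors $e$ and $j_ne$ are orthogonal and of equal length for $m_n$.
So this sum equals $(A_{n,t}a_n)\,T_n(v)=\rho_nT_n(v)$. Finally,
$\rho_n=1$ at the points of $C_n\cap B$.
\end{proof}

There is a simpler analogue in the height direction.

\begin{lemma}
\label{lem:height}
Let $H_n\subset[-3r,3r]$ be compact sets with $|H_n|\to0$. Then there
are smooth functions $b_n(s)$ converging uniformly to zero on $B$, and
numbers $\delta_n\to0$, such that $L_nb_n(v)\ge-\delta_n|v|^2$ on $B$,
and
\[
L_nb_n(v)\ge S_n(v)-\delta_n|v|^2
\]
at the points of $B$ with height in $H_n$.
\end{lemma}

\begin{proof}
Choose smooth functions $\chi_n\ge0$ on $\R$, equal to $1$ on $H_n$,
with $\int\chi_n\to0$. Solve $b_n''=\chi_n$ with $b_n(0)=b_n'(0)=0$.
Then $b_n\to0$ in $C^1([-3r,3r])$, and the Hessian terms in
\eqref{eqn:levi} add up to $\chi_nS_n(v)$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:limit}}

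We first reduce to a local statement. If the conclusion holds for $q$,
then $q$ is itself a limit of points of $C_n$, and so it can take the
place of $p$. Any point in the leaf is reached from $p$ by finitely many
short steps along a compact path. It is therefore enough to treat the
case where, in the coordinates of \S\ref{sec:coordinates},
\[
p=(0,0),\quad\quad q=(z_1,0),\quad\quad |z_1|<r.
\]

Let $Q$ be the closed disc of radius $2r$ centered at $z_1$. After
shrinking $D$, we can find a small open disc $Q_0$ centered at $z_1$
such that $\overline{Q_0}\times D\subset V$ for large $n$. Put
\[
H_n\eqdef s\big(C_n\cap(\overline{Q_0}\times D)\big).
\]
Suppose that \eqref{eqn:heights} fails. After passing to a subsequence,
we have $|H_n|\to0$. We will construct a subharmonic function on $C_n$
with an interior maximum.

{\em Step 1.\/} Let $h:Q\to\R$ be a smooth function which is a strictly
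decreasing function of $|z-z_1|$, and which equals $|z-z_1|^{-2}$
outside $Q_0$. Then $\Delta h>0$ on $Q\setminus Q_0$, and $h(0)$ exceeds
the value of $h$ on $\partial Q$. Define
\[
F\eqdef h(z)-\mu|w|^2,
\]
where the constant $\mu$ is so large that
\begin{equation}
\label{eqn:peak}
F(p)>\max_{\partial B}F.
\end{equation}

{\em Step 2.\/} By \eqref{eqn:leaf}, over the compact set $(Q\setminus
Q_0)\times D$ the form $LF$ is positive on every nonzero vector on which
$T$ vanishes. By compactness of the unit sphere bundle, for a
sufficiently large constant $\kappa$:
\begin{description}
\item{(i)} $LF+\kappa T$ is positive definite over $(Q\setminus
  Q_0)\times D$.
\item{(ii)} $LF+\kappa(S+T)$ is positive definite over all of $B$.
\end{description}
Fix such a $\kappa$. Since $J_n\to J$ smoothly, the corresponding forms
for $J_n$ have a positive lower bound on these sets which is independent
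of $n$, once $n$ is large.

{\em Step 3.\/} Using Lemmas~\ref{lem:transverse} and \ref{lem:height},
define
\[
F_n\eqdef F+\kappa(a_n+b_n).
\]
We claim that for large $n$, the form $L_nF_n$ is positive definite at
every point $(z,w)$ of $C_n\cap B$. If $z\notin Q_0$, this follows from
(i) and the two lemmas. If $z\in Q_0$, then the height of the point lies
in $H_n$, and it follows from (ii) and the two lemmas.

By \eqref{eqn:laplace}, the function $F_n\circ u_n$ is subharmonic on
$u_n^{-1}(\op{int}B)$. Its Laplacian is positive wherever $du_n\neq0$,
which is a dense set. By the strong maximum principle it has no local
maximum there.

On the other hand, $F_n\to F$ uniformly and $p_n\to p$. So by
\eqref{eqn:peak}, for large $n$ the maximum of $F_n$ on the compact set
$C_n\cap B$ is attained in the interior of $B$. This is a contradiction.
\qed

\section{Invariant sets of Reeb flows}
\label{sec:reeb}

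\begin{proof}[Proof of Theorem~\ref{thm:reeb}]
Let $\lambda$ be the contact form, let $\psi^t$ be its Reeb flow, and
fix an admissible $J$ and a metric on $Y$.

{\em Step 1.\/} We choose the curves. For each $n$, let $\ell_n$ be the
period bound given by Lemma~\ref{lem:contactCurves} with $\epsilon=1/n$.
By the Arzel\`a-Ascoli theorem, if a contact form is sufficiently
$C^\infty$-close to $\lambda$, then all of its Reeb orbits of period at
most $\ell_n$ lie within distance $1/n$ of $P$. We can thus choose
nondegenerate contact forms $\lambda_n\to\lambda$, points $y_n\in
Y\setminus N$, admissible $J_n\to J$, and $J_n$-holomorphic curves
$C_n$, such that:
\begin{itemize}
\item $C_n$ passes through $(0,y_n)$ and has area less than $1/n$.
\item The Reeb orbits at the ends of $C_n$ lie within distance $1/n$ of
  $P$.
\end{itemize}
Discard finitely many $n$, so that these orbits lie in $\op{int}N$.

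The height is subharmonic on $C_n$, because $-ds\circ J_n=\lambda_n$ and
$d\lambda_n$ is nonnegative on $C_n$. It is not constant on any open
subset of the domain. Indeed, on such a set $\lambda_n$ and $d\lambda_n$
would both pull back to zero, making the map constant. Hence the height
has no local maximum on $C_n$.

{\em Step 2.\/} We cut the curves where they last leave $\op{int}N$.
Define
\[
s_n\eqdef\max\{s\mid(s,x)\in C_n\mbox{ for some }x\notin\op{int}N\}.
\]
The set on the right is closed and contains $0$. It is bounded above
because the positive ends of $C_n$ approach orbits in $\op{int}N$. Let
$(s_n,x_n)\in C_n$ attain the maximum.

Every point of $C_n$ at height $s_n$ is a limit of higher points of
$C_n$, and these project to $\op{int}N$. It follows that $x_n\in\partial
N$, and that
\[
K_n\eqdef\overline{\{x\in Y\mid(s,x)\in C_n\mbox{ for some }s\ge s_n\}}
\]
is contained in $N$.

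Choose a component of the set $\{s>s_n\}$ in the domain of $C_n$ whose
image comes within distance $1/n$ of $(s_n,x_n)$. The height is
unbounded on this component, since otherwise it would have a local
maximum by properness. So the closure of its projection to $Y$ is a
compact connected set $G_n\subset K_n$ which comes within distance $1/n$
of both $\partial N$ and $P$.

Pass to a subsequence so that $K_n$ and $G_n$ converge in the Hausdorff
metric to compact sets $K_\infty$ and $G$. Then $G\subset
K_\infty\subset N$. The set $G$ is connected, and it intersects both $P$
and $\partial N$.

{\em Step 3.\/} We show that $K_\infty$ is invariant. Let $x\in
K_\infty$ and $t\in\R$. There are points $(s_n',x_n')\in C_n$ with
$s_n'\ge s_n$ and $x_n'\to x$. Let $W$ be an open neighborhood of
$\psi^t(x)$. Apply Proposition~\ref{prop:limit} to the translates of
$C_n$ by $-s_n'$, with
\[
p=(0,x),\quad\quad q=(1,\psi^t(x)),\quad\quad V=(0,2)\times W.
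\]
For large $n$, we obtain a point of $C_n$ above height $s_n$ which
projects to $W$. Thus $K_n$ intersects $W$. As $W$ was arbitrary,
$\psi^t(x)\in K_\infty$.

The connected component $K$ of $K_\infty$ containing $G$ is also
invariant under the flow, and it has the required properties.
\end{proof}

\section{Invariant sets of homeomorphisms}
\label{sec:homeo}

We now prove Theorem~\ref{thm:homeo}. The mapping tori of
diffeomorphisms approximating $f$ need not converge smoothly. We deal
with this by confining the bad behavior to a thin layer, and crossing
that layer only at heights where the curve carries little area.

\subsection{Choice of almost complex structures}

Fix an $\omega$-compatible complex structure $j$ on $\Sigma$. Distances
on $\Sigma$ will be measured in the metric $m\eqdef\omega(\cdot,j\cdot)$.

Let $\phi$ be a diffeomorphism preserving some area form
$\omega'\ge\omega$. An admissible almost complex structure on $\R\times
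Y_\phi$ amounts to a path $\{j_t\}_{t\in[0,1]}$ of complex structures on
$\Sigma$, inducing the given orientation, which descends smoothly to
$Y_\phi$. Put $m_t\eqdef\omega(\cdot,j_t\cdot)$, and let $c(t)$ be the
least number such that $m\le c(t)m_t$. We can arrange that
\begin{equation}
\label{eqn:thin}
\int_0^1c(t)\,dt<2,
\end{equation}
and that $j_t=j$ for $t\le3/4$. To do so, take any path from $j$ to
$\phi^*j$, and traverse it during a sufficiently short subinterval of
$(3/4,1)$. Condition \eqref{eqn:thin} survives small perturbations.

For each $n$, let $d_n$ be given by Lemma~\ref{lem:surfaceCurves} with
$\epsilon=1/n$. If a diffeomorphism is sufficiently $C^0$-close to $f$,
then its periodic points of period at most $d_n$ lie within distance
$1/n$ of $P$. We can therefore choose diffeomorphisms $\phi_n$
converging uniformly to $f$, preserving area forms $\omega_n\ge\omega$,
together with points $y_n\in\Sigma\setminus N$, admissible $J_n$, and
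curves $C_n$ in $\R\times Y_{\phi_n}$, such that:
\begin{itemize}
\item $J_n$ satisfies \eqref{eqn:thin}, and over $[0,3/4]\times\Sigma$
  it converges smoothly to the almost complex structure given by the
  constant path $j$.
\item $C_n$ passes through $(0,1/2,y_n)$ and has $\omega_n$-area less
  than $1/n$.
\item The periodic points at the ends of $C_n$ lie in $\op{int}N$ and
  within distance $1/n$ of $P$.
\end{itemize}
Here $n$ is assumed large. Note that $\phi_n^{-1}\to f^{-1}$ uniformly
as well.

Since $\omega\le\omega_n$, the parts of the curves $C_n$ over
$M\eqdef(0,3/4)\times\Sigma$ have $\omega$-area tending to zero. So
Proposition~\ref{prop:limit} applies to them, and to any translates of
them, using the fixed stable Hamiltonian structure $(dt,\omega)$ on $M$.

\subsection{Good heights}
\label{sec:sheets}

The projection $(s,t):\R\times Y_{\phi_n}\to\R\times S^1$ is
holomorphic. The curve $C_n$ has too little area to cover a fiber, so
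its domain is a finite branched cover of $\R\times S^1$.

Suppose that $s$ is not the height of a branch point. After cutting
$Y_{\phi_n}$ open to $[0,1]\times\Sigma$, the part of $C_n$ at height
$s$ consists of finitely many paths
\[
t\longmapsto(s,t,w_i(t)),\quad\quad t\in[0,1],
\]
which we call {\bf strands\/}. There is a permutation $\nu$ of the
strands such that
\begin{equation}
\label{eqn:match}
w_{\nu(i)}(0)=\phi_n(w_i(1)).
\end{equation}
Call such a height $s$ {\bf good\/} if each of the paths $w_i$ has
$m$-length at most $\eta_n\eqdef\sqrt2\,n^{-1/4}$.

\begin{lemma}
\label{lem:good}
The set of heights which are not good for $C_n$ has measure at most
$n^{-1/2}$.
\end{lemma}

\begin{proof}
Away from the branch points, $C_n$ is locally a union of graphs of maps
$w(s,t)$ satisfying $\partial_tw=j_t\partial_sw$. On such a graph,
$\omega$ pulls back to $|\partial_tw|^2_{m_t}\,ds\wedge dt$. So the
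function
\[
e_n(s)\eqdef\sum_i\int_0^1|w_i'(t)|^2_{m_t}\,dt
\]
has integral over $\R$ less than $1/n$. Hence $e_n\le n^{-1/2}$ outside
a set of measure at most $n^{-1/2}$. By the Cauchy-Schwarz inequality
and \eqref{eqn:thin}, each strand at height $s$ satisfies
\[
\int_0^1|w_i'(t)|_m\,dt\le\int_0^1c(t)^{1/2}|w_i'(t)|_{m_t}\,dt\le(2e_n(s))^{1/2}.
\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:homeo}}

Let $C_n'$ denote the part of $C_n$ on which $t\in[1/3,2/3]$. Define
\[
s_n\eqdef\max\{s\mid(s,t,x)\in C_n'\mbox{ for some $t$ and some }x\notin\op{int}N\}.
\]
As in \S\ref{sec:reeb}, the maximum exists. Say that it is attained at
$(s_n,t_n,x_n)$. Let
\[
K_n\eqdef\overline{\{x\in\Sigma\mid(s,t,x)\in C_n'\mbox{ for some $t$ and some }s>s_n\}}
\;\subset\;N.
\]

Because $C_n$ is a branched cover of $\R\times S^1$, the ray
$[s_n,\infty)\times\{t_n\}$ lifts to a path in $C_n$ starting at
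$(s_n,t_n,x_n)$. The closure of its projection to $\Sigma$ is a compact
connected set $G_n\subset K_n$. This set contains $x_n$, which is
therefore in $\partial N$. It also contains a periodic point at a
positive end of $C_n$. Pass to a subsequence so that $K_n\to K$ and
$G_n\to G$ in the Hausdorff metric. Then $G\subset K\subset N$, and $G$
is connected and intersects both $P$ and $\partial N$.

It remains to show that $f(K)=K$. Let $x\in K$, and choose points
$(s_n',t_n',x_n')\in C_n'$ with $s_n'>s_n$ and $x_n'\to x$. After
passing to a further subsequence, we can assume that $t_n'$ converges.
Given $\delta>0$, let $W$ be the open ball of radius $\delta$ around
$x$. Apply Proposition~\ref{prop:limit} to the translates of $C_n$ by
$-s_n'$, with
\[
q=(1,1/2,x),\quad\quad V=(0,2)\times(1/3,2/3)\times W.
\]
We find that the set of heights in $(s_n',s_n'+2)$ at which $C_n'$ has a
point over $W$ has measure bounded away from zero. By
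Lemma~\ref{lem:good}, when $n$ is large one of these heights is good.
Fix such a height, and a strand $w_i$ at that height which intersects
$W$.

Both endpoints of $w_i$ are within distance $\delta+\eta_n$ of $x$. The
height exceeds $s_n$, so the points $w_{\nu(i)}(1/2)$ and
$w_{\nu^{-1}(i)}(1/2)$ belong to $K_n$. Using \eqref{eqn:match} and the
fact that the height is good, we obtain
\[
\op{dist}\big(\phi_n(w_i(1)),K_n\big)\le\eta_n,\quad\quad
\op{dist}\big(\phi_n^{-1}(w_i(0)),K_n\big)\le\eta_n.
\]
Letting $n\to\infty$ shows that $K$ intersects both $f(\overline W)$ and
$f^{-1}(\overline W)$. Letting $\delta\to0$ then shows that $f(x)$ and
$f^{-1}(x)$ belong to $K$. \qed

\section{Proofs of the corollaries}
\label{sec:cor}

\begin{proof}[Proof of Corollary~\ref{cor:LY}]
Let $X$ denote $Y$ or $\Sigma$.

(a) Suppose that $\Lambda\neq X$ is compact, invariant and locally
maximal, and that it contains $P$. Then $\Lambda$ has a compact
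neighborhood $N\neq X$ whose invariant subsets all lie in $\Lambda$, and
hence avoid $\partial N$. This contradicts Theorem~\ref{thm:reeb} or
Theorem~\ref{thm:homeo}.

(b) Suppose that $O$ is a nonempty minimal open invariant set. A
periodic orbit is nowhere dense, so $\Lambda\eqdef X\setminus O$
contains $P$. Choose an open ball whose closure lies in $O$. Every orbit
in $O$ enters this ball. So the complement of the ball is a neighborhood
of $\Lambda$ whose invariant subsets lie in $\Lambda$. This contradicts
(a).

(c) Let $\Lambda\neq X$ be closed and invariant. By (b), some orbit in
$X\setminus\Lambda$ is not dense in $X\setminus\Lambda$. Adding its
closure to $\Lambda$ gives a strictly larger proper closed invariant
set. In particular, $\Lambda$ cannot contain every point whose orbit is
not dense. The closure of the set of such points is therefore $X$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:anosov}]
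We recall the standard argument that a hyperbolic $P$ is locally
maximal. The orbits of two nearby periodic points are joined in both
directions by transverse heteroclinic orbits, given by the intersections
of their local stable and unstable manifolds. By the shadowing lemma,
these heteroclinic orbits lie in $P$. Since periodic points are dense in
$P$, it follows by continuity that $P$ has local product structure. Thus
$P$ is locally maximal \cite{fisher}. By Corollary~\ref{cor:LY}(a) we
have $P=Y$, so the flow is Anosov.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:SHS}]
We can assume that some trajectory is dense, since otherwise there is
nothing to prove. Write $d\lambda=\theta\omega$. Differentiating gives
$d\theta\wedge\omega=0$, so the function $\theta$ is invariant under the
flow, and hence constant.

If $\theta\neq0$, then $\lambda$ is a contact form with Reeb vector
field $R$, and Corollary~\ref{cor:LY}(c) applies.

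If $\theta=0$, then $\lambda$ is closed. Approximating it by a closed
form with rational periods, as in \cite{tischler}, gives a fibration
over the circle whose fibers are connected and transverse to $R$. The
return map $\phi$ of a fiber preserves the restriction of $\omega$. Up
to a time change the flow is the suspension of $\phi$, and $\omega$
corresponds to $\omega_\phi$. By hypothesis the class of $\phi$ is
rational. Now apply Corollary~\ref{cor:LY}(c) to $\phi$ and suspend.
\end{proof}

\end{document}
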